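\documentclass[10pt]{amsart}
\usepackage{amssymb, enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\ca}{$C^*$-algebra}

\title[Actions on regular monotone completions]{Actions of groups and tensor categories on regular monotone completions}
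\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The regular monotone completion of a simple, separable, unital, infinite dimensional
$C^*$-algebra is a type III $AW^*$-factor which is not a von Neumann algebra. We classify
its symmetries. Every countable unitary tensor category has an outer action on this factor,
and only one up to cocycle conjugacy. It follows that actions of countable groups are
classified by their characteristic invariants, that kernels are classified by their lifting
obstructions, and that irreducible subfactors of finite index are classified by their standard
invariants. In particular, any two outer actions of a countable group on simple, separable,
unital, infinite dimensional $C^*$-algebras become cocycle conjugate on the injective envelopes.

These are the counterparts of theorems of Connes, Jones, Ocneanu and Popa on the hyperfinite
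II$_1$ factor. In contrast to those theorems, ours require no amenability of any kind.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The classification of symmetries of factors began with the work of Connes \cite{Con} on
automorphisms of the hyperfinite II$_1$ factor $\mathcal{R}$. Jones \cite{Jon_fin} and Ocneanu
\cite{Ocn} classified the actions of finite and of amenable groups on $\mathcal{R}$, and Popa
\cite{Pop} classified amenable subfactors; see \cite{Tom} for a treatment in terms of tensor
categories. Amenability is essential here. Every nonamenable group has outer actions on
$\mathcal{R}$ which are not cocycle conjugate \cite{Jon_conv}, and there are continuous families of
hyperfinite subfactors with the same standard invariant \cite{BNP}.

For simple \ca s, the available theorems involve $K$-theoretic invariants and need
hypotheses such as amenability or the Rokhlin property. Examples are the work of Izumi
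\cite{Izu_Rp}, of Gabe and Szab\'o \cite{GabSza}, and, for kernels, of Gir\'on Pacheco and
Szab\'o \cite{GirSza}.

There is a third setting, in which Baire category takes the place of measure. Wright
\cite{Wri} and Hamana \cite{Ham_reg} associated to a unital \ca\ $A$ its regular monotone
completion $\widehat{A}$, which lies between $A$ and its injective envelope $I(A)$. When $A$ is simple,
separable and infinite dimensional, $\widehat{A}$ is a type III factor but not a von Neumann
algebra. Automorphisms of $A$ extend to $\widehat{A}$, and Sait\^o and Wright \cite{SaiWri_out}
proved that outer automorphisms remain outer. The commutative side of this theory is well
understood. Sullivan, Weiss and Wright \cite{SWW} showed that there is only one generically ergodic
countable equivalence relation modulo meagre sets, and its cocycles and normalizer were studied by Golodets,
Kulagin and Sinel'shchikov \cite{GKS}. For the factors $\widehat{A}$, on the other hand, we know
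of no classification result for actions, not even for a single automorphism.

In this paper, we solve this classification problem for all countable groups and all
countable unitary tensor categories. The following theorem collects our results.

\begin{thm*}
Let $M$ be the regular monotone completion of a simple, separable, unital, infinite
dimensional \ca, and let $G$ be a countable group.
\begin{enumerate}
\item Every countable unitary tensor category has an outer action on $M$
(Theorem~\ref{thm:Exist}), which is unique up to cocycle conjugacy (Theorem~\ref{thm:Unique});
\item Arbitrary actions of $G$ on $M$ are classified, up to cocycle conjugacy, by their
characteristic invariants (Theorem~\ref{thm:Groups});
\item Conjugacy classes of embeddings $G\to\Out(M)$ correspond bijectively to elements of
$H^3(G,\T)$ (Corollary~\ref{cor:Kernels});
\item The group $\Out(M)$ is simple (Corollary~\ref{cor:Simple});
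\item Irreducible finite index subfactors $\iota(M)\subseteq M$ are classified by their standard invariants,
and every irreducible standard invariant occurs (Theorem~\ref{thm:Subfactors});
\item Any two outer actions of $G$ on simple, separable, unital, infinite dimensional \ca s
induce cocycle conjugate actions on the injective envelopes (Corollary~\ref{cor:Envelopes}).
\end{enumerate}
\end{thm*}

Three comments on the scope of these results are in order. The problem is the natural analog of the
one solved by Connes, Jones, Ocneanu and Popa, but we have not seen it stated as a conjecture.
Our arguments give no information about von Neumann algebras. Finally,
Theorem~\ref{thm:Unique} allows the two actions to be on different factors, so for the trivial
category it says that $M$ does not depend on the \ca\ we start with. We make no claim of priority for this
special case; our subject is the classification of the actions.

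The main technical result is Proposition~\ref{prop:Excision}. It compresses any element of
$M$, approximately in norm, into a finite dimensional algebra of intertwiners. It rests on
excision of pure states \cite{AAP} and on an outerness criterion in the tradition of Kishimoto
\cite{Kis} and Izumi \cite{Izu_incl}. We use it to place inside $M$ a path model, of the kind
familiar from subfactor theory \cite{Wen,Pop}. As in \cite{SWW}, the model only has to meet
countably many local requirements, and this is why no F{\o}lner condition is needed.

Throughout, homomorphisms are $*$-homomorphisms, and subalgebras and endomorphisms are unital.

\section{An excision process}

We first describe the class of factors that we work with.

\subsection{Monotone completions}

A unital \ca\ $M$ is \emph{monotone complete} if every bounded increasing net in $M_{\sa}$ has a
supremum. A positive map is \emph{normal} if it preserves such suprema. We use the following
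standard facts; see \cite{Ber} and \cite{SaiWri_book}. A monotone complete \ca\ is an
$AW^*$-algebra, and the maps $x\mapsto axa^*$ are normal. If $x\in M_{\sa}$, if $\lambda$ is in the
spectrum of $x$, and if $\ep>0$, then there is a nonzero projection $p$ commuting with $x$ such
that $\|xp-\lambda p\|<\ep$.

Let $B\subseteq M$ be a $C^*$-subalgebra. The smallest subset of $M_{\sa}$ which contains
$B_{\sa}$ and is closed under limits of bounded monotone nets is the self-adjoint part of a
$C^*$-subalgebra \cite{Ham_reg}, called the \emph{monotone closure} of $B$. Normal maps which
agree on $B$ agree on its monotone closure. One says that $B$ is \emph{order dense} if every
$x\in M_{\sa}$ is the least upper bound of $\{b\in B_{\sa}\colon b\leq x\}$. If $B$ is order dense
and its monotone closure is $M$, then $M$ is called a \emph{regular monotone completion} of $B$.

Recall from \cite{Ham_inj} that the injective envelope $I(B)$ is monotone complete, and that it is
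\emph{rigid}: the identity is the only unital completely positive map $I(B)\to I(B)$ fixing $B$
pointwise.

\begin{thm}\label{thm:HamWri} (Hamana \cite{Ham_reg}, Wright \cite{Wri}.)
Let $B$ be a unital \ca.
\begin{enumerate}
\item The monotone closure $\widehat{B}$ of $B$ in $I(B)$ is a regular monotone completion of $B$.
\item Every isomorphism between unital \ca s extends uniquely to an isomorphism between any
regular monotone completions of them.
\item If $B$ is simple, separable and infinite dimensional, then $\widehat{B}$ is a factor of type III.
\end{enumerate}
\end{thm}

It is convenient to express order density in terms of projections.

\begin{df}\label{df:Wright}
Let $M$ be a monotone complete \ca. A set $\mathcal{P}$ of nonzero projections in $M$ is
\emph{coinitial} if for every nonzero projection $p\in M$ and every $\ep>0$ there is
$q\in\mathcal{P}$ with $\|(1-p)q\|<\ep$. A $C^*$-subalgebra is \emph{coinitial} if the set of its nonzero
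projections is. We call $M$ a \emph{Wright factor} if it is a factor of type III and has a
countable coinitial set.
\end{df}

\begin{prop}\label{prop:Wright}
\begin{enumerate}
\item In a Wright factor, every nonzero projection is the range of an isometry. In particular,
Wright factors are simple and purely infinite.
\item Let $A$ be a simple, separable, unital, infinite dimensional \ca. Then $\widehat{A}$ is a
Wright factor. If $A$ is purely infinite, then $A$ is coinitial in $\widehat{A}$.
\end{enumerate}
\end{prop}
\begin{proof}
(1). If $p$ and $p'$ are orthogonal projections, no nonzero projection $q$ satisfies both
$\|(1-p)q\|<1/2$ and $\|(1-p')q\|<1/2$. Hence orthogonal families of nonzero projections are
countable. In a type III $AW^*$-factor with this property, all nonzero projections are equivalent
\cite{Ber}.

(2). Let $D\subseteq A_{\sa}$ be a countable dense set. For each $a\in D$ with $a_+\neq 0$, fix a
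nonzero projection $q_a$ in the hereditary subalgebra of $\widehat{A}$ generated by $a_+$. Then
$q_aaq_a\geq 0$. If $A$ is purely infinite, we can take $q_a\in A$.

Let $p\in\widehat{A}$ be a nonzero projection, let $K>0$, and set $x=p-K(1-p)$. Since $x_+\neq 0$,
order density gives $a\in A_{\sa}$ with $a\leq x$ and $a_+\neq 0$. After subtracting a small scalar
and perturbing, we may assume that $a\in D$. Then
\[0\leq q_axq_a=q_a-(K+1)q_a(1-p)q_a,\]
so $\|(1-p)q_a\|^2\leq 1/(K+1)$. Thus the $q_a$ form a coinitial set, and
Theorem~\ref{thm:HamWri} completes the proof.
\end{proof}

We will need a converse, for which the following observation is useful.

\begin{rem}\label{rem:Move}
Let $q_0\neq 0$ and $r$ be projections in a \ca\ $B$, and suppose that $q_0rq_0\geq c^2q_0$ for some
$c>0$. Set $g=(q_0rq_0)^{-1}q_0r\in B$, the inverse being taken in $q_0Bq_0$. Then $\|g\|\leq 1/c$,
and $rq_0g$ is a nonzero projection dominated by $r$.
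\end{rem}

\begin{lma}\label{lma:Local}
Let $M$ be a monotone complete \ca, and let $B\subseteq M$ be a coinitial $C^*$-subalgebra. Given
$x\in M$, a nonzero projection $r\in B$ and $\ep>0$, there is a nonzero projection $q\in B$ with
$q\leq r$ and $\dist(xq,B)<\ep$.
\end{lma}
\begin{proof}
The conclusion is inherited by nonzero subprojections of $q$ in $B$. We may therefore treat the real and
imaginary parts of $x$ in turn, and assume that $x=x^*$.

Choose a nonzero projection $p\in rMr$ and $\lambda\in\mathbb{R}$ with $\|rxp-\lambda p\|<\ep/4$.
For small $\delta>0$, choose a nonzero projection $q_0\in B$ with $\|(1-p)q_0\|<\delta$. Then
$q_0rq_0\geq(1-\delta^2)q_0$, and Remark~\ref{rem:Move} gives a nonzero projection $r_1\leq r$ in $B$ with
$\|(1-p)r_1\|\leq\delta(1-\delta^2)^{-1/2}$. If $\delta$ is small enough, then
\begin{equation}\label{eq:r1}
\|rxr_1-\lambda r_1\|<\ep/2.
\end{equation}

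Set $y=(1-r_1)xr_1$, set $h=r_1+y$, and set $C=1+\|y\|$. Since $h^*h$ is invertible in $r_1Mr_1$, the
element $p_1=h(h^*h)^{-1}h^*$ is a nonzero projection. We have $(1-r_1-y)h=0$, and hence
$(1-r_1-y)p_1=0$. Let $0<\delta<1/(2C)$, and choose a nonzero projection $q_1\in B$ with
$\|(1-p_1)q_1\|<\delta$. Then
\[\|q_1-hr_1q_1\|=\|(1-r_1)q_1-yq_1\|\leq C\delta.\]
As $\|h\|\leq C$, this implies $q_1r_1q_1\geq(2C)^{-2}q_1$. By Remark~\ref{rem:Move}, there is $g\in B$ with
$\|g\|\leq 2C$ such that $q=r_1q_1g$ is a nonzero projection under $r_1$. Now $yq=yq_1g$ is within
$2C^2\delta$ of $(1-r_1)q_1g\in B$, and $r_1xq$ is within $\ep/2$ of $\lambda q$ by \eqref{eq:r1}.
Since $xq=r_1xq+yq$, it suffices to take $\delta$ with $2C^2\delta<\ep/2$.
\end{proof}

\begin{prop}\label{prop:Coinitial}
Let $M$ be a Wright factor, and let $B\subseteq M$ be a coinitial $C^*$-subalgebra. Then $M$ is a
regular monotone completion of $B$.
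\end{prop}
\begin{proof}
We begin with order density. Let $x,y\in M_{\sa}$ satisfy $x\not\leq y$. We must find $b\in B_{\sa}$ with
$b\leq x$ and $b\not\leq y$. Take a nonzero projection on which the compression of $x-y$ is strictly
positive, and then a nonzero subprojection on which the compression of $x$ is almost scalar. This produces
a nonzero projection $p$, and numbers $\mu\in\mathbb{R}$ and $\eta>0$, such that
\[pxp\geq(\mu+2\eta)p \quad\mbox{and}\quad pyp\leq(\mu-2\eta)p.\]
If $q\in B$ is a nonzero projection with $\|(1-p)q\|$ small enough, then $qxq\geq(\mu+\eta)q$ and
$qyq\leq(\mu-\eta)q$. For large $K$, the element $b=\mu q-K(1-q)$ satisfies $b\leq x$. Compressing by $q$
shows that $b\not\leq y$.

Let $N$ be the monotone closure of $B$, which is also coinitial. Let $x\in M$ and $\ep>0$. We show
that $\dist(x,N)\leq\ep$. Fix a coinitial set $\{e_n\colon n\in\N\}$. We construct orthogonal
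projections $q_n\in N$, and elements $b_n\in Nq_n$, such that $\|xq_n-b_n\|<2^{-n}\ep$ and
\begin{equation}\label{eq:Exhaust}
\|(q_1+\cdots+q_n)e_n\|\geq 1/4.
\end{equation}
Set $r_n=1-(q_1+\cdots+q_{n-1})$. If $\|(1-r_n)e_n\|\geq 1/4$, take $q_n=b_n=0$. Otherwise, choose a
nonzero projection $f\in N$ with $\|(1-e_n)f\|<1/20$. Then $\|(1-r_n)f\|<3/10$ and
$\|(1-e_n)r_nf\|<7/20$. Remark~\ref{rem:Move} gives a nonzero projection $r\leq r_n$ in $N$ with
$\|(1-e_n)r\|<1/2$. Lemma~\ref{lma:Local} now provides $b_n$ and a nonzero projection $q_n\leq r$. Since
$\|e_nq_n\|>1/2$, condition \eqref{eq:Exhaust} holds.

The projections $s_n=q_1+\cdots+q_n$ increase to $1$. Indeed, if $s$ is their supremum, then
$\|se_n\|\geq 1/4$ for all $n$, and coinitiality forces $1-s=0$. Set
\[z=x-\sum_{n\in\N}(xq_n-b_n).\]
Then $\|x-z\|\leq\ep$ and $zq_n=b_n$, so $zs_n\in N$ for all $n$. For $k=0,1,2,3$, the elements
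$(z+i^k)s_n(z+i^k)^*\in N$ increase to $(z+i^k)(z+i^k)^*$, which therefore belongs to $N$. We conclude that
$z=\frac{1}{4}\sum_{k=0}^3 i^k(z+i^k)(z+i^k)^*$ belongs to $N$.
\end{proof}

\subsection{Outer actions and excision}

For endomorphisms $\sigma$ and $\tau$ of a unital \ca\ $A$, write
\[(\sigma,\tau)=\{t\in A\colon t\sigma(a)=\tau(a)t \mbox{ for all } a\in A\}.\]
These are the morphism spaces of a strict $C^*$-tensor category $\End(A)$, whose tensor product is
composition. We say that $\sigma$ has \emph{finite index} if there are an endomorphism $\bar\sigma$,
and multiples of isometries $R\in(\id,\bar\sigma\sigma)$ and $\bar R\in(\id,\sigma\bar\sigma)$, such that
$\bar R^*\sigma(R)=R^*\bar\sigma(\bar R)=1$; see \cite{LonRob}.

\begin{lma}\label{lma:Index}
Let $A$ be a unital \ca, and let $\sigma$ be an endomorphism of finite index. Set
$\phi(a)=\|R\|^{-2}R^*\bar\sigma(a)R$ for $a\in A$.
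\begin{enumerate}
\item We have $a=\sigma(R^*\bar\sigma(a))\bar R$ for all $a\in A$.
\item The map $\phi$ is unital, completely positive and faithful, and
$\phi(a\sigma(x))=\phi(a)x$ for all $a,x\in A$.
\item If $A$ is monotone complete, then $\sigma$ is normal.
\end{enumerate}
\end{lma}
\begin{proof}
For (1), note that $\sigma(R^*)\sigma\bar\sigma(a)\bar R=\sigma(R)^*\bar Ra=a$. In (2), only faithfulness needs
proof. If $a\geq 0$ and $\phi(a)=0$, then $R^*\bar\sigma(a)=0$, so $a=0$ by (1). For (3), let $(x_\lambda)$
decrease to $0$, and set $y=\inf\sigma(x_\lambda)\geq 0$. Then $0\leq\phi(y)\leq x_\lambda$ for all $\lambda$,
so $y=0$.
\end{proof}

Results like the next one go back to Kishimoto \cite{Kis} for automorphisms, and to Izumi
\cite{Izu_incl} for endomorphisms. We give a direct proof of the version we need.

\begin{lma}\label{lma:Kishimoto}
Let $A$ be a simple, unital, purely infinite \ca, and let $\sigma$ be an endomorphism of finite index
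with $(\id,\sigma)=0$. For every $b\in A$ and every $\ep>0$, there is an isometry $z\in A$ with
$\|z^*b\sigma(z)\|<\ep$.
\end{lma}
\begin{proof}
For $c\in A$, let $m(c)$ be the infimum of $\|z^*c\sigma(z)\|$ over all isometries $z\in A$. Regard $A$ as
acting irreducibly on a Hilbert space $H$, which is necessarily infinite dimensional, and set
\[\Hi=\{U\in\mathcal{B}(H)\colon Ua=\sigma(a)U \mbox{ for all } a\in A\}.\]
This is a Hilbert space, since $U^*U'$ is a scalar for $U,U'\in\Hi$.

\emph{Claim 1: $\Hi$ is finite dimensional.} Let $U_1,\ldots,U_k\in\Hi$ be orthonormal. The operator
$U_i^*\bar R$ intertwines $\id$ and $\bar\sigma$, so $\bar R^*U_iU_i^*\bar R$ is a scalar. This scalar is at least
$\|R\|^{-2}$, because $R^*U_i^*\bar R=U_i^*\sigma(R)^*\bar R=U_i^*$. Summing over $i$ gives
$k\leq\|R\|^2\|\bar R\|^2$.

\emph{Claim 2: for $c\in A$ and a unit vector $\xi\in H$, we have}
\[\dist(c^*\xi,\Hi\xi)^2\leq\|c\|^2-m(c)^2.\]
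Let $\omega$ be the pure state given by $\xi$, and set $L=\{a\in A\colon a\xi=0\}$. Then
$\ker\omega=L+L^*$. Let $(1-h_\lambda)$ be an increasing approximate unit for $L\cap L^*$. Each $h_\lambda$
has norm one, and
\[\lim_\lambda\|h_\lambda ah_\lambda-\omega(a)h_\lambda^2\|=0\]
for all $a\in A$; see Proposition~2.2 in \cite{AAP}. The net $\sigma(h_\lambda)$ decreases strongly to the
projection $Q$ onto $\{\zeta\in H\colon\sigma(L)\zeta=0\}$. For $\zeta\in QH$, we have
$\langle\sigma(a)\zeta,\zeta\rangle=\omega(a)\|\zeta\|^2$, so $a\xi\mapsto\sigma(a)\zeta$ defines an element of $\Hi$.
Thus $QH\subseteq\Hi\xi$.

By pure infiniteness, there are isometries $z$ with $\|h_\mu z-z\|$ arbitrarily small. Hence
$\|h_\mu c\sigma(h_\mu)\|\geq m(c)$ for all $\mu$. Since $h_\lambda\geq h_\mu^2$ for $\mu\geq\lambda$, we get
\[\omega(c\sigma(h_\lambda)c^*)=\lim_\mu\|h_\mu c\sigma(h_\lambda)c^*h_\mu\|\geq m(c)^2.\]
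Passing to the limit in $\lambda$ gives $\|Qc^*\xi\|\geq m(c)$, and the claim follows.

\emph{Claim 3: if $T\in\mathcal{B}(H)$ satisfies $\dist(T\xi,\C\xi)\leq\delta$ for all unit vectors $\xi$, then
$\dist(T,\C1)\leq 9\delta$.} We have $|\langle T\xi,\eta\rangle|\leq\delta$ whenever $\xi$ and $\eta$ are orthonormal.
Applying this also to the pair $(\xi\pm\eta)/\sqrt{2}$, we obtain
$|\langle T\xi,\xi\rangle-\langle T\eta,\eta\rangle|\leq 4\delta$. Any two unit vectors are orthogonal to a third,
so the numerical range of $T$ has diameter at most $8\delta$. This proves the claim.

Now choose isometries $z_n$ such that $b_n=z_n^*b\sigma(z_n)$ satisfies $\|b_n\|\to m(b)$. Since
$m(b)\leq m(b_n)\leq\|b_n\|$, the numbers $\delta_n=(\|b_n\|^2-m(b_n)^2)^{1/2}$ tend to zero. Let
$U_1,\ldots,U_k$ be an orthonormal basis of $\Hi$. By Claim~2, we have
$\|(1-\sum_iU_iU_i^*)b_n^*\|\leq\delta_n$, and Claim~3 applies to each $U_i^*b_n^*$ with $\delta=\delta_n$. Therefore
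\[\dist(b_n^*,\Hi)\leq(1+9k)\delta_n.\]
By Claim~1, a subsequence of $(b_n^*)$ converges in norm. Its limit lies in
$\Hi\cap A=(\id,\sigma)=0$, so $m(b)=0$.
\end{proof}

By a \emph{unitary tensor category} we mean a rigid $C^*$-tensor category with simple unit $\one$ which is closed
under finite direct sums and subobjects; see \cite{LonRob}. We do not allow a zero object. Such a category
is \emph{countable} if it has countably many isomorphism classes of simple objects.

\begin{df}\label{df:Action}
An \emph{action} of a unitary tensor category $\Cc$ on a unital \ca\ $A$ is a unitary tensor functor
$\rho\colon\Cc\to\End(A)$. It is \emph{outer} if it is fully faithful. Actions $\rho$ on $A$ and $\rho'$ on $A'$
are \emph{cocycle conjugate} if there are an isomorphism $\Phi\colon A\to A'$ and a unitary monoidal natural
isomorphism from $\Phi\rho\Phi^{-1}$ to $\rho'$.
\end{df}

We write $\rho_Y$ for the endomorphism associated to an object $Y$. It has finite index, with
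conjugate $\rho_{\bar Y}$.

\begin{rem}\label{rem:Strict}
The category $\Cc$ is equivalent to the strict category whose objects are finite words in the objects of $\Cc$.
Every action is isomorphic, through this equivalence, to a strict one, which sends $(Y_1,\ldots,Y_n)$ to
$\rho_{Y_1}\cdots\rho_{Y_n}$. Until the end of Section~3, we therefore assume that categories and actions are
strict. Thus
\[\rho_{Y\otimes Z}=\rho_Y\rho_Z,\qquad\rho(t\otimes 1_Y)=\rho(t),\qquad\rho(1_Y\otimes t)=\rho_Y(\rho(t)).\]
When only one action is involved, we write $t$ for $\rho(t)$. A cocycle conjugacy consists of an isomorphism
$\Phi$ and unitaries $u_Y\in A'$ satisfying
\begin{equation}\label{eq:CC}
\begin{gathered}
\Ad(u_Y)\circ\Phi\circ\rho_Y=\rho'_Y\circ\Phi,\qquad u_Z\Phi(\rho(t))=\rho'(t)u_Y,\\
u_{Y\otimes Z}=\rho'_Y(u_Z)u_Y
\end{gathered}
\end{equation}
for all objects $Y,Z$ and all $t\in\Cc(Y,Z)$.
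\end{rem}

For an isometry $z$, the map $a\mapsto\rho_U(z)^*a\rho_U(z)$ fixes $\Cc(U,U)$ pointwise. We now show that such
maps behave approximately like retractions onto $\Cc(U,U)$.

\begin{prop}\label{prop:Excision}
Let $M$ be a Wright factor, let $\rho$ be an outer action of a unitary tensor category $\Cc$ on $M$, and let
$U$ be an object. Given $a\in M$ and $\ep>0$, there are an isometry $z\in M$ and $t\in\Cc(U,U)$ such that
\[\|\rho_U(z)^*a\rho_U(z)-t\|<\ep.\]
\end{prop}
\begin{proof}
Use Lemma~\ref{lma:Index} to write $a=\rho_U(y)\bar R$, with $y\in M$ and $\bar R\in\Cc(\one,U\otimes\bar U)$.
Choose simple objects $Y_1,\ldots,Y_n$ and isometries $s_k\in\Cc(Y_k,\bar U\otimes U)$ with
$\sum_ks_ks_k^*=1$. We may assume that $Y_k=\one$ whenever $Y_k\cong\one$. Set $b_k=ys_k$ and
$t_k=\rho_U(s_k^*)\bar R\in\Cc(U,U\otimes Y_k)$. Then $a=\sum_k\rho_U(b_k)t_k$, and for every isometry $z$ we have
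\[\rho_U(z)^*a\rho_U(z)=\sum_{k=1}^n\rho_U\big(z^*b_k\rho_{Y_k}(z)\big)t_k.\]
It is therefore enough to find $z$ such that $z^*b_k\rho_{Y_k}(z)$ is as close as we wish to a scalar when
$Y_k=\one$, and to zero otherwise.

Each of these conditions persists when $z$ is replaced by $zz'$ for an isometry $z'$, so we can arrange them one
at a time. For $Y_k\neq\one$, outerness gives $(\id,\rho_{Y_k})=0$, and we apply Lemma~\ref{lma:Kishimoto}. For
$Y_k=\one$, we treat real and imaginary parts in turn. A self-adjoint element is almost scalar on some nonzero
projection, and this projection is the range of an isometry by Proposition~\ref{prop:Wright}.
\end{proof}

\section{Path models and uniqueness}

We now build, inside $M$, an inductive limit which depends only on the category. The following lemma is the
inductive step.

\begin{lma}\label{lma:Step}
Let $M$ be a Wright factor, and let $\rho$ be an outer action of a unitary tensor category $\Cc$ on $M$. Let $U$ and
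$X$ be objects, and suppose that $\Cc(\bar U,X)$ contains a nonunitary isometry. Given a nonzero projection
$p\in M$ and $\ep>0$, there are a unitary $w\in M$ and an isometry $S\in\Cc(\one,U\otimes X)$ such that
\[\|(1-p)\rho_U(w)S\|<\ep.\]
\end{lma}
\begin{proof}
Let $j\in\Cc(\bar U,X)$ be a nonunitary isometry. Choose an isometry $v\in M$ with $vv^*=p$, and write
$v=\rho_U(y)\bar R$ as in Lemma~\ref{lma:Index}. Let $\delta>0$. By Proposition~\ref{prop:Excision}, applied to $\bar U$ and
$y^*y$, there are an isometry $z$ and $t\in\Cc(\bar U,\bar U)$ such that $y_1=y\rho_{\bar U}(z)$ satisfies
$\|y_1^*y_1-t\|<\delta$. We may assume that $t\geq 0$, by starting with $\delta/2$ and replacing $t$ by the positive
part of its real part.

Let $e\in\Cc(\bar U,\bar U)$ be the spectral projection of $t$ for $[2\delta,\infty)$. Then
$\|y_1(1-e)\|^2\leq 3\delta$ and $ey_1^*y_1e\geq\delta e$. Hence $y_1e=v_0|y_1e|$ for a partial isometry $v_0$ with
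$v_0^*v_0=e$. Since $\big\||y_1e|-t^{1/2}e\big\|\leq\delta^{1/2}$, we obtain
\begin{equation}\label{eq:Polar}
\|y_1-v_0t^{1/2}e\|<3\delta^{1/2}.
\end{equation}

Choose isometries $s,s'\in M$ with orthogonal ranges, and set $v_1=v_0\rho_{\bar U}(s)$. Since $e$ commutes with
$\rho_{\bar U}(M)$, we have $v_1^*v_1=e$. Moreover, $v_1v_1^*\neq 1$. This is clear if $e=0$, and otherwise
$v_0\rho_{\bar U}(s')$ is a nonzero partial isometry whose range is orthogonal to that of $v_1$. The partial
isometry $je$ also has initial projection $e$, and its range is not $1$. All nonzero projections in $M$ are
equivalent, so there is a unitary $w\in M$ with $wje=v_1$.

Set $S_0=\rho_U(jt^{1/2}e)\bar R\in\Cc(\one,U\otimes X)$. Then
\[\rho_U(w)S_0=\rho_U\big(v_0t^{1/2}e\,\rho_{\bar U}(s)\big)\bar R
\quad\mbox{and}\quad vzs=\rho_U\big(y_1\rho_{\bar U}(s)\big)\bar R.\]
By \eqref{eq:Polar}, these elements are within $\eta=3\delta^{1/2}\|\bar R\|$ of each other. The second one is an
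isometry with range under $p$. As $S_0^*S_0$ is a scalar, for $\eta<1$ the element $S=S_0/\|S_0\|$ is an isometry
with $\|(1-p)\rho_U(w)S\|\leq\eta/(1-\eta)$. This is less than $\ep$ when $\delta$ is small.
\end{proof}

\begin{df}\label{df:Path}
Let $(X_n)_{n\in\N}$ be a sequence of objects of $\Cc$. Set $W_0=\one$ and $W_n=W_{n-1}\otimes X_n$. For objects $Y$ and
$Z$, let $\B(Y,Z)$ be the algebraic direct limit of the spaces $\Cc(Y\otimes W_n,Z\otimes W_n)$, for $n\geq 0$, under the maps
$T\mapsto T\otimes 1_{X_{n+1}}$. We call $\B$ the \emph{path model} of the sequence.

Given an action $\rho$ on $M$ and unitaries $w_n\in M$, set $V_0=1$ and $V_n=V_{n-1}\rho_{W_{n-1}}(w_n)$. The
associated \emph{realization} of $\B$ is given by
\[\pi(T)=\rho_Z(V_n)\rho(T)\rho_Y(V_n)^*\]
for $T\in\Cc(Y\otimes W_n,Z\otimes W_n)$.
\end{df}

This is compatible with the connecting maps, because
$\rho(T)\rho_{Y\otimes W_n}(w_{n+1})=\rho_{Z\otimes W_n}(w_{n+1})\rho(T)$. The resulting maps $\pi\colon\B(Y,Z)\to M$ are linear
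and isometric, and they preserve adjoints and composition. They also satisfy
\begin{equation}\label{eq:Equiv}
\pi(1_X\otimes T)=\rho_X(\pi(T))\quad\mbox{and}\quad\pi(t)=\rho(t)
\end{equation}
for all objects $X$, all $T\in\B(Y,Z)$, and all $t\in\Cc(Y,Z)\subseteq\B(Y,Z)$.

\begin{df}\label{df:Generating}
A realization $\pi$ is \emph{generating} if for every object $Y$, every nonzero projection $p\in M$ and every
$\ep>0$, there is a nonzero partial isometry $T\in\B(\one,Y)$ with $\|(1-p)\pi(T)\|<\ep$.
\end{df}

\begin{prop}\label{prop:Models}
Let $\Cc$ be a countable unitary tensor category, and let $\rho$ and $\rho'$ be outer actions of $\Cc$ on Wright
factors $M$ and $M'$. Then there is a path model which has generating realizations $\pi$ in $M$ and $\pi'$ in $M'$.
\end{prop}
\begin{proof}
Fix coinitial sets $\{p_m\colon m\in\N\}\subseteq M$ and $\{p'_m\colon m\in\N\}\subseteq M'$, and a countable set of representatives for the
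isomorphism classes of objects. It suffices to verify Definition~\ref{df:Generating} for these objects and projections.
Enumerate all triples $(Y,m,k)$, where $Y$ is a representative and $m,k\in\N$.

Suppose that $W_{n-1}$, $V_{n-1}\in M$ and $V'_{n-1}\in M'$ have been constructed, and let $(Y,m,k)$ be the $n$-th
triple. Set
\[U=Y\otimes W_{n-1}\quad\mbox{and}\quad X_n=\bar U\oplus\overline{W_{n-1}}.\]
Apply Lemma~\ref{lma:Step} to $U$, $X_n$ and the projection $\rho_Y(V_{n-1})^*p_m\rho_Y(V_{n-1})$, with $\ep=1/k$. We
obtain a unitary $w_n$ and an isometry $S\in\Cc(\one,Y\otimes W_n)$. Since
$\rho_Y(V_n)=\rho_Y(V_{n-1})\rho_U(w_n)$, we have
\[\|(1-p_m)\rho_Y(V_n)\rho(S)\|<1/k.\]
Because $X_n$ contains $\overline{W_{n-1}}$, there is an isometry $S_1\in\Cc(\one,W_n)$. Then $T=SS_1^*$ is a nonzero
partial isometry in $\B(\one,Y)$, and $\|(1-p_m)\pi(T)\|<1/k$.

The object $X_n$ does not depend on the action. We can therefore choose $w'_n\in M'$ in the same way, using $p'_m$.
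\end{proof}

\begin{lma}\label{lma:Generating}
Let $\rho$ be an action on a Wright factor $M$, let $\pi$ be a generating realization of a path model $\B$, and let
$X$ and $Y$ be objects.
\begin{enumerate}
\item The factor $M$ is a regular monotone completion of the norm closure of $\pi(\B(Y,Y))$.
\item If $a\in M$ satisfies $a\rho_X(\pi(T))=0$ for all $T\in\B(\one,Y)$, then $a=0$.
\end{enumerate}
\end{lma}
\begin{proof}
(1). The projections $\pi(TT^*)$, with $T$ as in Definition~\ref{df:Generating}, form a coinitial set. Now use
Proposition~\ref{prop:Coinitial}.

(2). Let $\phi$ be the map associated to $\rho_X$ in Lemma~\ref{lma:Index}, and set $b=\phi(a^*a)$. Then $b\pi(T)=0$ for
all $T\in\B(\one,Y)$. If $b\neq 0$, choose a nonzero projection $p$ commuting with $b$ such that $bp\geq\frac{1}{2}\|b\|p$.
For a nonzero partial isometry $T$ with $\|(1-p)\pi(T)\|<1/2$, we get $pb\pi(T)\neq 0$, which is a contradiction. So
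$b=0$, and $a=0$ by faithfulness of $\phi$.
\end{proof}

We have arrived at our main theorem.

\begin{thm}\label{thm:Unique}
Let $\Cc$ be a countable unitary tensor category, let $M$ and $M'$ be Wright factors, and let $\rho$ and $\rho'$ be
outer actions of $\Cc$ on $M$ and $M'$. Then $\rho$ and $\rho'$ are cocycle conjugate. In particular, $M\cong M'$.
\end{thm}
\begin{proof}
Let $\B$, $\pi$ and $\pi'$ be as in Proposition~\ref{prop:Models}. By Lemma~\ref{lma:Generating} and
Theorem~\ref{thm:HamWri}, for every object $Z$ there is a unique isomorphism $\Phi_Z\colon M\to M'$ with
$\Phi_Z(\pi(T))=\pi'(T)$ for all $T\in\B(Z,Z)$. Set $\Phi=\Phi_{\one}$.

We first construct the unitaries $u_Y$. Given $Y$, set $Z=\one\oplus Y$. Let $i,j\in M$ and $i',j'\in M'$ be the
images of the inclusions of $\one$ and $Y$ into $Z$. Then $\Phi_Z(ii^*)=i'i'^*$ and $\Phi_Z(jj^*)=j'j'^*$. The map
$x\mapsto i'^*\Phi_Z(ixi^*)i'$ is an isomorphism which sends $\pi(T)$ to $\pi'(T)$ for $T\in\B(\one,\one)$, so it equals
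$\Phi$. The element
\[u_Y=j'^*\Phi_Z(ji^*)i'\]
is a unitary in $M'$. For $S\in\B(\one,Y)$, the element $j\pi(S)i^*=(ji^*)(i\pi(S)i^*)$ lies in $\pi(\B(Z,Z))$. Therefore
\begin{equation}\label{eq:u1}
\pi'(S)=j'^*\Phi_Z(j\pi(S)i^*)i'=u_Y\Phi(\pi(S)).
\end{equation}

Now let $Y$ and $Z$ be arbitrary objects, and let $T\in\B(Y,Z)$. For all $S\in\B(\one,Y)$, equation \eqref{eq:u1} gives
\[u_Z\Phi(\pi(T))\Phi(\pi(S))=\pi'(TS)=\pi'(T)u_Y\Phi(\pi(S)).\]
By part (2) of Lemma~\ref{lma:Generating}, with $X=\one$, it follows that
\begin{equation}\label{eq:u2}
u_Z\Phi(\pi(T))=\pi'(T)u_Y.
\end{equation}

We check the three identities in \eqref{eq:CC}. The second is \eqref{eq:u2} for $T\in\Cc(Y,Z)$. For the first, apply
\eqref{eq:u2} to $1_Y\otimes T$ with $T\in\B(\one,\one)$. By \eqref{eq:Equiv}, the maps $\Ad(u_Y)\circ\Phi\circ\rho_Y$ and
$\rho'_Y\circ\Phi$ agree on $\pi(\B(\one,\one))$. They are normal by Lemma~\ref{lma:Index}, so they agree on $M$.

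For the third, let $S\in\B(\one,Z)$. We apply \eqref{eq:u2} to $1_Y\otimes S$ at the first step, \eqref{eq:u1} at the second,
and the identity just proved at the third, to get
\begin{align*}
u_{Y\otimes Z}\Phi(\rho_Y(\pi(S)))&=\rho'_Y(\pi'(S))u_Y\\
&=\rho'_Y(u_Z)\rho'_Y(\Phi(\pi(S)))u_Y\\
&=\rho'_Y(u_Z)u_Y\Phi(\rho_Y(\pi(S))).
\end{align*}
Part (2) of Lemma~\ref{lma:Generating} gives $u_{Y\otimes Z}=\rho'_Y(u_Z)u_Y$.

The last assertion is the case of the category of finite dimensional Hilbert spaces, which acts on any Wright factor by
direct sums of the identity.
\end{proof}

\section{Further classification results}

Our next goal is existence. We obtain it by completing actions on \ca s.

\begin{lma}\label{lma:Extend}
Let $A$ be a unital \ca, and let $\sigma$ be an endomorphism of $A$ of finite index. Then $\sigma$ extends uniquely to a normal
endomorphism $\widehat{\sigma}$ of $\widehat{A}$. If $\sigma'$ is another such endomorphism, then every isometry in
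$(\sigma,\sigma')$ belongs to $(\widehat{\sigma},\widehat{\sigma}')$.
\end{lma}
\begin{proof}
We will use the following fact. Suppose that $\theta$ is unital and completely positive, that $v$ is an isometry, and that
$\psi=v^*\theta(\cdot)v$ is a homomorphism. Then $\theta(x)v=v\psi(x)$ for all $x$. Indeed, the Schwarz inequality gives
\[\big(\theta(x)v-v\psi(x)\big)^*\big(\theta(x)v-v\psi(x)\big)\leq\psi(x^*x)-\psi(x)^*\psi(x)=0.\]

Extend $\sigma$ and $\bar\sigma$ to unital completely positive maps $\tau$ and $\bar\tau$ on $I(A)$. Their multiplicative domains
contain $A$. Set $\phi(a)=\|R\|^{-2}R^*\bar\tau(a)R$. Rigidity gives $\phi\circ\tau=\id$, so $\bar\tau\tau(x)R=Rx$ by the fact above.
Likewise, $\tau\bar\tau(x)\bar R=\bar Rx$. Hence $a=\tau(R^*\bar\tau(a))\bar R$ for all $a\in I(A)$, and $\phi$ is faithful as in
Lemma~\ref{lma:Index}. For $x\in I(A)$, the element $d=\tau(x^*x)-\tau(x)^*\tau(x)$ is positive, and
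\[\phi(d)\leq x^*x-\phi(\tau(x))^*\phi(\tau(x))=0.\]
So $d=0$, and $\tau$ is a homomorphism. By symmetry, so is $\bar\tau$. Thus $\tau$ has finite index, and it is normal by
Lemma~\ref{lma:Index}. It therefore preserves the monotone closure $\widehat{A}$ of $A$. Uniqueness follows from normality.

If $v\in(\sigma,\sigma')$ is an isometry, then the normal maps $v^*\widehat{\sigma}'(\cdot)v$ and $\widehat{\sigma}$ agree on $A$, and
hence on $\widehat{A}$. The fact above shows that $v\in(\widehat{\sigma},\widehat{\sigma}')$.
\end{proof}

\begin{prop}\label{prop:Complete}
Let $A$ be a simple, separable, unital, purely infinite \ca, and let $\rho$ be an outer action of a unitary tensor category
$\Cc$ on $A$. Then $\rho$ extends to an outer action on $\widehat{A}$.
\end{prop}
\begin{proof}
Every morphism in $\Cc$ is a linear combination of products $s's^*$, where $s$ and $s'$ are isometries. So
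Lemma~\ref{lma:Extend} extends $\rho$ to an action $\widehat{\rho}$. Since $\widehat{A}$ is a factor, Frobenius reciprocity reduces
outerness to showing that $(\id,\widehat{\rho}_Y)=0$ for every simple $Y\not\cong\one$.

Let $t\in(\id,\widehat{\rho}_Y)$ and $\ep>0$. By Proposition~\ref{prop:Wright} and Lemma~\ref{lma:Local}, there are a nonzero
projection $q\in A$ and $a\in A$ with $\|tq-a\|<\ep$. Choose an isometry $z_0\in A$ with $qz_0=z_0$. Apply
Lemma~\ref{lma:Kishimoto} to $z_0^*a^*\rho_Y(z_0)$ to find an isometry $z_1\in A$ such that $z=z_0z_1$ satisfies
$\|\rho_Y(z)^*az\|<\ep$. Since $t=\rho_Y(z)^*tqz$, we get $\|t\|<2\ep$. Hence $t=0$.
\end{proof}

\begin{thm}\label{thm:Exist}
Let $\Cc$ be a countable unitary tensor category, and let $M$ be a Wright factor. Then there is an outer action of $\Cc$ on $M$.
\end{thm}
\begin{proof}
We may assume that $\Cc$ has countably many objects. By \cite{BHP}, there is a fully faithful unitary tensor functor from $\Cc$
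to the category of finite index bimodules over $L(\mathbb{F}_\infty)$. Tensor these bimodules with the standard bimodule of a type
III von Neumann factor with separable predual. Finite index bimodules over a type III factor are given by endomorphisms, so we
obtain an outer action $\rho$, by normal endomorphisms, on a type III von Neumann factor $N$ with separable predual.

As a \ca, $N$ is simple and purely infinite. A countable closing-off argument (see Section~II.8.5 of \cite{Bla}) gives a
separable, weakly dense, simple, purely infinite $C^*$-subalgebra $A\subseteq N$ which is invariant under every $\rho_Y$, and which
contains the images of all morphisms and the unitaries of the tensor structure. The restricted action is outer by weak density.
By Proposition~\ref{prop:Complete}, it extends to an outer action on $\widehat{A}$. Finally, $\widehat{A}\cong M$ by
Proposition~\ref{prop:Wright} and Theorem~\ref{thm:Unique}.
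\end{proof}

We now turn to groups. Actions $\alpha$ on $M$ and $\beta$ on $M'$ of a group $G$ are \emph{cocycle conjugate} if there are an
isomorphism $\Phi\colon M\to M'$ and unitaries $v_g\in M'$ such that $v_{gh}=v_g\beta_g(v_h)$ and
$\Phi\alpha_g\Phi^{-1}=\Ad(v_g)\beta_g$ for all $g,h\in G$. The following invariant is due to Jones \cite{Jon_fin}.

\begin{df}\label{df:Char}
Let $\alpha\colon G\to\Aut(M)$ be an action on a factor. Set
\[E_\alpha=\{(u,n)\in\mathcal{U}(M)\times G\colon\alpha_n=\Ad(u)\}.\]
This is a central extension by $\T$ of the normal subgroup $N_\alpha=\{n\in G\colon\alpha_n\mbox{ is inner}\}$, and $G$ acts on it by
$g\cdot(u,n)=(\alpha_g(u),gng^{-1})$. Actions $\alpha$ and $\beta$ \emph{have the same characteristic invariant} if $N_\alpha=N_\beta$ and
there is an equivariant isomorphism $E_\alpha\to E_\beta$ which induces the identity on $\T$ and on $N_\alpha$.
\end{df}

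\begin{thm}\label{thm:Groups}
Let $G$ be a countable group, and let $\alpha$ and $\beta$ be actions of $G$ on Wright factors $M$ and $M'$. Then $\alpha$ and $\beta$ are
cocycle conjugate if and only if they have the same characteristic invariant. In particular, any two outer actions are cocycle conjugate.
\end{thm}
\begin{proof}
Given a cocycle conjugacy $(\Phi,v)$, the cocycle identity shows that $(u,n)\mapsto(v_n^*\Phi(u),n)$ is an isomorphism
$E_\alpha\to E_\beta$ of the required kind.

For the converse, let $\mathcal{G}_\alpha$ be the strict $C^*$-tensor category whose objects are the elements of $G$, with
$\mathcal{G}_\alpha(g,h)=(\alpha_g,\alpha_h)$. Each of these spaces has dimension at most one, and a unitary $u$ belongs to
$\mathcal{G}_\alpha(g,h)$ exactly when $(u,hg^{-1})\in E_\alpha$. Composition and adjoints are given by the group operations of $E_\alpha$.
Tensoring with $1_k$ on the right does not change $u$, and tensoring on the left is the action of $k$. Hence an isomorphism as in
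Definition~\ref{df:Char} induces a strict isomorphism $\mathcal{G}_\alpha\to\mathcal{G}_\beta$.

Let $\Cc$ be the countable unitary tensor category obtained from $\mathcal{G}_\alpha$ by adjoining direct sums. Since $\End(M)$ and
$\End(M')$ have direct sums, $\alpha$ and $\beta$ extend to outer actions of $\Cc$ which are strict on $\mathcal{G}_\alpha$.
Theorem~\ref{thm:Unique} gives $\Phi$ and unitaries $u_g$ with $\Ad(u_g)\Phi\alpha_g\Phi^{-1}=\beta_g$ and $u_{gh}=\beta_g(u_h)u_g$. Now take
$v_g=u_g^*$.
\end{proof}

\begin{cor}\label{cor:Envelopes}
Let $A$ and $B$ be simple, separable, unital, infinite dimensional \ca s, let $G$ be a countable group, and let
$\alpha\colon G\to\Aut(A)$ and $\beta\colon G\to\Aut(B)$ be pointwise outer actions. Then the induced actions on $\widehat{A}$ and
$\widehat{B}$ are cocycle conjugate, and so are the induced actions on $I(A)$ and $I(B)$.
\end{cor}
\begin{proof}
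By \cite{SaiWri_out}, an outer automorphism of such an algebra remains outer on its completion. The first assertion then follows from
Theorem~\ref{thm:Groups}. For the second, note that $I(\widehat{A})=I(A)$ and $I(\widehat{B})=I(B)$, and that isomorphisms extend
uniquely to injective envelopes.
\end{proof}

An injective homomorphism $G\to\Out(M)$ is called a \emph{$G$-kernel}. It has a lifting obstruction in $H^3(G,\T)$. Lifts of
$G$-kernels with obstruction $[\omega]$ correspond to outer actions of the category of $G$-graded Hilbert spaces with associator
$\omega$; see, for example, \cite{GirSza}.

\begin{cor}\label{cor:Kernels}
Let $M$ be a Wright factor, and let $G$ be a countable group. The lifting obstruction is a bijection from the set of conjugacy classes
of $G$-kernels on $M$ onto $H^3(G,\T)$.
\end{cor}
\begin{proof}
Injectivity follows from Theorem~\ref{thm:Unique}, and surjectivity from Theorem~\ref{thm:Exist}.
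\end{proof}

For $\mathcal{R}$, simplicity of the outer automorphism group is due to Connes \cite{Con}.

\begin{cor}\label{cor:Simple}
Let $M$ be a Wright factor. If $\theta,\gamma\in\Out(M)$ are nontrivial, then $\gamma$ is a product of four conjugates of $\theta$. In
particular, $\Out(M)$ is simple.
\end{cor}
\begin{proof}
Since $H^3(\Z,\T)=0$, Corollary~\ref{cor:Kernels} shows that elements of infinite order exist and are all conjugate. Let $\theta_1$ and
$\theta_2$ be nontrivial, and let $C_1$ and $C_2$ be the cyclic groups they generate. Pull back their obstructions along the two
retractions from $C_1*C_2$, and add them. The resulting class restricts to the given classes on $C_1$ and $C_2$. By
Corollary~\ref{cor:Kernels}, there are conjugates $\theta_1'$ and $\theta_2'$ of $\theta_1$ and $\theta_2$ which generate a copy of $C_1*C_2$. In
particular, $\theta_1'\theta_2'$ has infinite order.

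Taking $\theta_1=\theta_2=\theta$, we see that every element of infinite order is a product of two conjugates of $\theta$. Taking
$\theta_1=\gamma$ and $\theta_2$ of infinite order, the identity $\theta_1'=(\theta_1'\theta_2')(\theta_2')^{-1}$ shows that $\gamma$ is a product of two
elements of infinite order.
\end{proof}

We close with subfactors. An \emph{irreducible finite index subfactor} of a Wright factor $M$ is an inclusion $\iota(M)\subseteq M$, where
$\iota$ is an endomorphism of finite index with $(\iota,\iota)=\C$. Normalize $R$ and $\bar R$ so that their norms agree, and set
\[\theta=\bar\iota\iota,\qquad w=R\in(\id,\theta),\qquad x=\bar\iota(\bar R)\in(\theta,\theta^2).\]
The \emph{standard invariant} of the subfactor is the countable unitary tensor category generated by $\theta$ in $\End(M)$, together with
the Q-system $(\theta,w,x)$ of Longo \cite{Lon}. Two standard invariants are \emph{isomorphic} if there is a unitary tensor equivalence
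which carries one Q-system to a Q-system unitarily isomorphic to the other.

\begin{thm}\label{thm:Subfactors}
Let $M$ be a Wright factor. Two irreducible finite index subfactors of $M$ are conjugate by an automorphism of $M$ if and only if their
standard invariants are isomorphic. Moreover, the standard invariant of every irreducible finite index subfactor of a II$_1$ factor
occurs.
\end{thm}
\begin{proof}
The ``only if'' direction is clear. Suppose that $\iota$ and $\iota'$ have isomorphic standard invariants. Apply Theorem~\ref{thm:Unique}
to the two resulting outer actions of the category generated by $\theta$. We obtain $\Phi\in\Aut(M)$ and a unitary $u\in M$ such that
\begin{equation}\label{eq:Q}
\Ad(u)\Phi\theta=\theta'\Phi,\qquad u\Phi(w)=w',\qquad\theta'(u)u\Phi(x)u^*=x'.
\end{equation}
By Lemma~\ref{lma:Index}, every element of $M$ has the form $\iota(a)\bar R$. The element $a$ is unique, since
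$a=R^*\bar\iota(\iota(a)\bar R)$. In these coordinates,
\[\iota(a)\bar R\,\iota(b)\bar R=\iota(a\theta(b)x)\bar R,\qquad\bar R^*=\iota(w^*x^*)\bar R,\qquad\iota(a)=\iota(aw^*)\bar R,\]
and similarly for $\iota'$. Comparing these formulas with \eqref{eq:Q} shows that
\[\Psi(\iota(a)\bar R)=\iota'(\Phi(a)u^*)\bar R'\]
defines an automorphism of $M$ with $\Psi\circ\iota=\iota'\circ\Phi$. In particular, $\Psi(\iota(M))=\iota'(M)$.

For the last assertion, recall from \cite{PopShl} that every such standard invariant is realized by an inclusion of two copies of
$L(\mathbb{F}_\infty)$. It is therefore given by $\bar X\otimes X$ for a simple object $X$ of a countable unitary tensor category. Let $\rho$ be
an outer action of this category on $M$, as provided by Theorem~\ref{thm:Exist}, and take $\iota=\rho_X$.
\end{proof}

\end{document}
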